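\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Du Val surfaces and the $n!$ theorem in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Kcal}{{\mathcal K}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\ext}{\wedge}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Pt}{\widetilde{P}}
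\newcommand{\Ht}{\tilde{H}}
\newcommand{\Kt}{\tilde{K}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{prob}[prop]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\begin{document}

\begin{abstract}
We study the normalization $\Xt_n$ of the isospectral Hilbert scheme of
$n$ points in $\CC^3$, a cover of degree $n!$ of the principal component
of the Hilbert scheme.  We prove that $\Xt_n$ is flat and Gorenstein over
every subscheme of finite projective dimension on a du Val surface.  We
also prove that it is not Cohen-Macaulay over any complete intersection
whose equations all vanish to order three.  We draw two consequences.

(1) The fiber of $\Xt_n$ over a general homogeneous complete intersection
of type $(a,b,c)$ has length $n!$ if and only if $\min(a,b,c)\le 2$.

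(2) The Macdonald positivity theorem extends to three parameters for a
class of plane partitions which includes all ordinary partitions and all
boxes $a\times b\times c$ with $1/a+1/b+1/c>1$.

The positive result uses the Procesi bundles of wreath products.  The
negative one comes from a cohomology class on the Hilbert scheme of four
points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite subscheme of length $n$ in affine space determines $n$ points,
counted with multiplicity.  Choosing an order for these points gives a
branched cover of the Hilbert scheme, the {\it isospectral Hilbert
scheme}.  For the plane, Haiman \cite{Hai01} proved that this cover is
normal, Gorenstein and flat.  Its fiber over the monomial ideal of a
partition $\mu$ is a doubly graded algebra of dimension $n!$, whose
Frobenius series is the transformed Macdonald polynomial $\Ht_\mu$.  This
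is the $n!$ theorem, and it implies Macdonald positivity.

Haiman suggested, with reservations, that the isospectral scheme over the
principal component might be normal and Cohen-Macaulay in every dimension
(\cite{Hai01}, Conjecture 5.2.1).  This would give an $n!$ theorem at
each smooth point of that component.  In particular it would give one for
every complete intersection, such as the ideal $(x^a,y^b,z^c)$ of a box.
Ercan \cite{Erc26} has recently disproved the conjecture for $n\ge 6$
points in each dimension $d\ge 3$.  He shows that the isospectral scheme
can fail to be normal even over a smooth point.

A failure of normality leaves open whether the {\it normalized} cover is
flat.  In the plane this weaker statement has its own proofs, due to
Ginzburg \cite{Gin12} and Losev \cite{Los19}.  In dimension three it asks
whether Haiman's vector bundle of rank $n!$ extends, as a vector bundle,
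from the planar subschemes to the other smooth points of the principal
component.  That is the question we take up.

The answer depends on the singularities of the surfaces which contain the
subscheme.  Theorem~\ref{t:duval} says that the bundle extends to every
subscheme of finite projective dimension on a surface with a du Val
singularity.  The box $a\times b\times c$ lies on the surface
$x^a+y^b+z^c=0$, so the theorem covers the planar boxes and the boxes
\begin{equation}\label{e:boxes}
2\times2\times c,\qquad 2\times3\times3,\qquad 2\times3\times4,\qquad
2\times3\times5 .
\end{equation}
For these and many other plane partitions we obtain a Schur positive
symmetric function in three parameters.  When any one parameter is set
to $1$, it becomes the product of the Macdonald polynomials of the slices
in the corresponding direction (Theorem~\ref{t:positivity}).  We claim no
connection with the functions in several alphabets which Zenkevich
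\cite{Zen17} and Morozov \cite{Mor18} attach to plane partitions.

In the other direction, Theorem~\ref{t:cubic} says that the bundle does
not extend to any complete intersection cut out by equations of order at
least three.  Thus Haiman's conjecture remains false if one both
normalizes and restricts to complete intersections.  The two theorems
settle the question for general homogeneous complete intersections of
every type.  They fall short of a full classification: we do not decide
the case of a complete intersection whose general surface has a double
point that is not du Val.

Both proofs build on earlier work.  For Theorem~\ref{t:duval} we use the
planar $n!$ theorem, the Procesi bundles of Bezrukavnikov and Kaledin
\cite{BeKa04}, and the symplectic resolution of the Hilbert scheme of a
du Val surface found by Craw, Gammelgaard, Gyenge and Szendr\H{o}i
\cite{CGGS21}.  The idea of studying the normalized isospectral scheme by
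means of an abstractly constructed Procesi bundle appears, for the plane,
in \cite{Los19}.  For Theorem~\ref{t:cubic} we show that flatness forces
a vanishing theorem for the family of length four subschemes, and then
construct a class which violates it.  The construction starts from
Haiman's description of the punctual Hilbert scheme inside the universal
family \cite{Hai98}.

Section~\ref{s:setup} contains the definitions and the statements of the
three theorems.  Theorems~\ref{t:duval} and \ref{t:positivity} are proved
in Section~\ref{s:duval}.  Theorem~\ref{t:cubic} is proved in
Section~\ref{s:cubic}, which does not depend on Section~\ref{s:duval}.
Section~\ref{s:other} gives an application to generic projections and
some open problems.

\section{The normalized isospectral Hilbert scheme}\label{s:setup}

\subsection{Planar algebras}\label{ss:planar}

We work over $\CC$.  A finite algebra or scheme is {\it curvilinear}
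(respectively, {\it planar}) if its embedding dimension is at most one
(respectively, two) at each point.

Let $B$ be a sheaf of algebras, locally free of rank $n$ on a reduced
scheme.  Multiplication in $B^{\otimes n}$, followed by projection on
$\det B=\ext^nB$, is a bilinear form.  We write
\[
P(B)=\operatorname{im}\bigl(B^{\otimes n}\to
(B^{\otimes n})^*\otimes\det B\bigr)
\]
for the quotient of $B^{\otimes n}$ by the radical of this form.  It is a
sheaf of algebras with an $S_n$ action.  We need Haiman's theorem in the
following form.

\begin{prop}[\cite{Hai01}, \S\S 3.7--3.9]\label{p:haiman}
Suppose that every fiber of $B$ is planar.  Then the form has constant
rank $n!$.  Hence $P(B)$ is locally free of rank $n!$, commutes with base
change, and carries a perfect pairing with values in $\det B$.  If $B$ is
the monomial algebra of a partition $\mu$, then the doubly graded
Frobenius series of $P(B)$ is $\Ht_\mu$.
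\end{prop}

Haiman states this for the tautological sheaf on $\Hilb^n(\CC^2)$.  The
version above follows because the rank depends only on the fiber algebra,
and every planar scheme embeds in $\CC^2$.  For algebras $B_1$, $B_2$ of
dimensions $n_1$, $n_2$, decomposing the tensor power by idempotents gives
\begin{equation}\label{e:product}
P(B_1\times B_2)\cong\Ind_{S_{n_1}\times S_{n_2}}^{S_{n_1+n_2}}
P(B_1)\otimes P(B_2).
\end{equation}

\subsection{The sheaf $\Pt$}\label{ss:Pt}

Let $H_n$ be the principal component of $\Hilb^n(\CC^3)$, that is, the
closure of the locus of reduced subschemes.  Let $B$ be its tautological
sheaf of algebras.  The isospectral Hilbert scheme $X_n$ is the reduced
fiber product of $H_n$ and $(\CC^3)^n$ over $S^n\CC^3$.  We denote its
normalization by $\Xt_n$, and set
\[
\Pt=\rho_*\Ocal_{\Xt_n},\qquad\text{where }\rho\colon\Xt_n\to H_n .
\]

\begin{defn}
For $Z\in H_n$, let $R_Z$ be the fiber of $\Pt$ at $Z$.  We say that $Z$
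has the {\it $n!$ property} if $\dim R_Z=n!$.
\end{defn}

We always have $\dim R_Z\ge n!$, with equality exactly when $\Pt$ is
locally free at $Z$.  So the $n!$ property is open.  At a smooth point of
$H_n$ it holds if and only if $\Xt_n$ is Cohen-Macaulay over $Z$.

Near a curvilinear subscheme, after a linear change of coordinates, the
universal ideal is
\begin{equation}\label{e:chart}
\bigl(p(x),\;y-a(x),\;z-b(x)\bigr),
\end{equation}
with $p$ monic of degree $n$ and $a$, $b$ of degree less than $n$.  The
coefficients of $p$, $a$, $b$ are coordinates on $H_n$.  Replacing those
of $p$ by its roots gives coordinates on $X_n$.  Thus $X_n$ is smooth over
the curvilinear locus, and $\Pt=P(B)$ there.  This also shows that the
curvilinear locus is open in $H_n$.

Suppose that $H_n$ is smooth at $Z$ and that the non-curvilinear locus
has codimension at least two near $Z$.  Since $\Pt$ is reflexive, it is
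then the direct image of $P(B)$ from the curvilinear locus.  The same
holds after any flat base change, and in particular over the completed
local ring at $Z$.  This has two consequences.  First, $\Pt=P(B)$ on the
planar locus near $Z$.  Second, the $n!$ property of $Z$ is unaffected by
formal changes of coordinates at the points of $Z$.

\subsection{Main theorems}\label{ss:main}

Write $\mm=(x,y,z)$.  A {\it du Val surface} is a quotient $\CC^2/\Gamma$
by a finite subgroup $\Gamma\subseteq\SL(2)$, possibly trivial, embedded
in $\CC^3$ as a hypersurface through the origin.

\begin{defn}
A finite subscheme $Z\subseteq\CC^3$ supported at the origin is {\it du
Val} if, after a formal change of coordinates, it lies on a du Val surface
$S$ and $\Ocal_Z$ has finite projective dimension over $\Ocal_S$.
\end{defn}

Planar subschemes supported at the origin are du Val.  So is a complete
intersection $V(f,g,h)$ at the origin, if $f$ has a du Val singularity.

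\begin{thm}\label{t:duval}
Let $Z$ be a du Val subscheme of length $n$.  Then $Z$ lies on $H_n$, is
a smooth point of $\Hilb^n(\CC^3)$, and has the $n!$ property.  Near $Z$
we have $\Pt\cong\Pt^*\otimes\det B$ as $\Pt$-modules, so $\Xt_n$ is
Gorenstein over $Z$.
\end{thm}

\begin{thm}\label{t:cubic}
Let $Z\subseteq\CC^3$ be a local complete intersection of length $n$
whose ideal at the origin is contained in $\mm^3$.  Then $\Xt_n$ is not
Cohen-Macaulay over $Z$, and $\dim R_Z>n!$.
\end{thm}

\begin{cor}
Let $Z$ be cut out by general forms of degrees $a\le b\le c$.  Then $Z$
has the $n!$ property if and only if $a\le2$.
\end{cor}

\begin{proof}
A plane and a quadric cone of rank three are du Val surfaces.  For
$a\ge3$, Theorem~\ref{t:cubic} applies.
\end{proof}

A {\it plane partition} is a finite order ideal $\pi\subseteq\NN^3$.  It
indexes the standard monomials of a monomial subscheme $Z_\pi$, and we
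call $\pi$ du Val if $Z_\pi$ is.  The boxes \eqref{e:boxes} are examples.
More generally, let $I_\mu\subseteq\CC[x,y]$ be the monomial ideal of a
partition $\mu$.  The prism of height $c$ over $\mu$ is du Val whenever
$I_\mu$ contains a $g$ such that $z^c+g$ has a du Val singularity, because
the surface $z^c+g=0$ is flat over the $(x,y)$-plane.  Taking $g=xy$, we
get all prisms over hooks.

The torus $(\CC^*)^3$ grades $R_{Z_\pi}$.  Let $q_1,q_2,q_3$ record the
degrees in $x,y,z$, and denote the Frobenius series of $R_{Z_\pi}$ by
\[
\Ht_\pi=\sum_{|\lambda|=n}\Kt_{\lambda\pi}(q_1,q_2,q_3)\,s_\lambda,
\qquad n=|\pi| .
\]
If $\pi$ lies in a coordinate plane, then by Proposition~\ref{p:haiman}
this is the transformed Macdonald polynomial, in the two parameters
belonging to that plane.  For general $\pi$, let $\pi(k,i)$ be the slice
$\{\alpha\in\pi:\alpha_k=i\}$, translated into the plane $\alpha_k=0$.

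\begin{thm}\label{t:positivity}
Let $\pi$ be a du Val plane partition, and put
$\delta=\sum_{\alpha\in\pi}\alpha$.  Then
\begin{itemize}
\item[(1)] $\Kt_{\lambda\pi}\in\NN[q_1,q_2,q_3]$ and
$\Kt_{\lambda\pi}(1,1,1)=\chi^\lambda(1)$;
\item[(2)] $\Ht_\pi|_{q_k=1}=\prod_i\Ht_{\pi(k,i)}$ for each $k=1,2,3$;
\item[(3)] $\Kt_{\lambda'\pi}(q_1,q_2,q_3)=
q^\delta\,\Kt_{\lambda\pi}(q_1^{-1},q_2^{-1},q_3^{-1})$.
\end{itemize}
\end{thm}

\section{Du Val subschemes}\label{s:duval}

\subsection{A vector bundle on the Hilbert scheme of the surface}

Fix $S=\CC^2/\Gamma$.  Let $\Gamma_n=\Gamma^n\rtimes S_n$ act on
$E=(\CC^2)^n$, so that $E/\Gamma^n=S^{\times n}$ is the Cartesian power of
$S$ and $E/\Gamma_n$ is its symmetric power.  We quote two results.

\begin{prop}[\cite{CGGS21}, Theorem 1.1]\label{p:cggs}
The reduced scheme $\Hilb^n(S)_{\rm red}$ is irreducible and normal.
There is a projective symplectic resolution $Y\to E/\Gamma_n$ which
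factors through a projective birational morphism
$Y\to\Hilb^n(S)_{\rm red}$.
\end{prop}

\begin{prop}[\cite{BeKa04}; see also \cite{Los15}, \S1.3]\label{p:bk}
There is a vector bundle $\Ecal$ on $Y$ with
$\End(\Ecal)\cong\CC[E]\rtimes\Gamma_n$ as algebras over
$\CC[E]^{\Gamma_n}$.
\end{prop}

Let $\Omega$ be the smooth locus of $\Hilb^n(S)_{\rm red}$.  Let
$\Omega^c\subseteq\Omega$ be the open set of curvilinear subschemes of
$S\setminus\{0\}$.

\begin{prop}\label{p:surface}
The vector bundle $P(B)$ on $\Omega^c$ extends to a vector bundle on
$\Omega$.
\end{prop}

\begin{proof}
The birational morphism from $Y$ is an isomorphism over the complement of
a subset of codimension two in $\Omega$.  A nowhere vanishing volume form
on $Y$ therefore descends to one on $\Omega$.  So the morphism is \'etale
over $\Omega$, and hence is an isomorphism there.

The invariants $\Fcal=\Ecal^{\Gamma^n}$ form a direct summand of $\Ecal$,
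which we regard as a vector bundle on $\Omega$.  It carries an action of
$\CC[S^{\times n}]\rtimes S_n$.  Generically $\End(\Ecal)$ is a matrix
algebra of size $|\Gamma_n|$.  So the generic fiber of $\Ecal$ is
one-dimensional over $\CC(E)$, and that of $\Fcal$ is one-dimensional
over $\CC(S^{\times n})$.

Let $\rho\colon X^c=\Spec P(B)\to\Omega^c$ be the isospectral cover.  It
is smooth, and $P(B)$ is the image of
$\Ocal_{\Omega^c}\otimes\CC[S^{\times n}]$ in $\CC(S^{\times n})$.  As
$\Fcal$ is torsion-free, $P(B)$ acts on it.  Thus $\Fcal|_{\Omega^c}$
comes from a Cohen-Macaulay sheaf of rank one on $X^c$, which must be a
line bundle.  This line bundle is $S_n$-equivariant.  By Hilbert's
Theorem 90 it has a non-zero invariant rational section, so it is
$\Ocal(D)$ for an $S_n$-invariant divisor $D$.

We may assume $n>1$.  The branch locus of $\rho$ is the irreducible
divisor of non-reduced subschemes.  Hence $D=\rho^*D_0+kR$ for a divisor
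$D_0$ and an integer $k$, where $R$ is the reduced ramification divisor.
Evaluation at the $n$ ordered points is a map $\rho^*B\to\Ocal^n$ whose
determinant is locally a Vandermonde determinant.  So
$\Ocal(-R)\cong\rho^*\det B$, and it follows that $\Ocal(D)\cong\rho^*L$
for a line bundle $L$ on $\Omega^c$.  Since $\Omega$ is smooth, $L$
extends to $\Omega$.  The required bundle is $\Fcal\otimes L^{-1}$.
\end{proof}

\subsection{Lifting}

To pass from $S$ to $\CC^3$ we use a standard argument from
Grothendieck's local Lefschetz theory \cite{SGA2}.

\begin{lem}\label{l:lift}
Let $T$ be the spectrum of a regular local ring, $T_0\subseteq T$ a
regular closed subscheme, and $W\subseteq T$ a closed subset such that
$W\cap T_0$ has codimension at least three in $T_0$.  A vector bundle
$\Fcal$ on $T\setminus W$ which is trivial on $T_0\setminus W$ is trivial.
\end{lem}

\begin{proof}
Intersecting with $T_0$ cannot increase codimension, so $W$ has
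codimension at least three in every regular scheme between $T_0$ and $T$.
By induction we may therefore assume $T_0=V(t)$.  The module
$H^1(T\setminus W,\Fcal)$ is finitely generated, by the finiteness theorem
of \cite{SGA2}, Expos\'e VIII.  We have $H^1(T_0\setminus W,\Ocal)=0$, so
multiplication by $t$ is surjective on this module.  By Nakayama's lemma
the module is zero.

Hence a basis of sections on $T_0\setminus W$ lifts to $T\setminus W$.
Line bundles on $T\setminus W$ are trivial, so the determinant of the
lifted sections is a regular function on $T$.  It is a unit on $T_0$, and
therefore on $T$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:duval}}

Choose coordinates so that $Z$ lies on the du Val surface $S=V(f)$.  By
the Hilbert--Burch theorem, the ideal of $Z$ in the local ring of $S$ is
generated by the maximal minors of an $r\times(r+1)$ matrix $M$.  We may
take its entries to be polynomials.

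Consider the affine space of pairs $(f',M')$ of the same format, with
entries of degree at most $e$, where $e$ is large.  Let $T$ be the
spectrum of its completed local ring at $(f,M)$, and let $T_0\subseteq T$
be defined by $f'=f$.  The Hilbert--Burch complex remains exact under
deformation.  So $f'$ and the minors of $M'$ define a flat deformation of
$Z$ over $T$, and we have morphisms
\begin{equation}\label{e:versal}
T\to\Hilb^n(\CC^3),\qquad T_0\to\Hilb^n(S).
\end{equation}
Every infinitesimal deformation of $Z$ in $\CC^3$ lies on a deformation of
$S$, since $f$ lifts to the deformed ideal.  Inside a given deformation
of $S$, every deformation of $Z$ comes from a lift of $M$, again by
Hilbert--Burch.  As $f$ and $M$ can be lifted freely, both Hilbert schemes
are smooth at $Z$.  (For $\Hilb^n(S)$, compare Zheng \cite{Zhe}.)  For
large $e$ the maps \eqref{e:versal} are surjective on tangent spaces, and
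hence flat.

We next estimate some codimensions in $T_0$.  The deformed subscheme meets
the origin where $M'(0)$ has rank less than $r$.  This locus has
codimension two.  On its complement the subscheme lies on the smooth
surface $S\setminus\{0\}$, whose Hilbert scheme is irreducible
\cite{Fog68}, with non-curvilinear locus of codimension at least two.  It
follows that $Z\in H_n$, and that the non-curvilinear locus has
codimension at least two in $T_0$, and hence in $T$.  In particular, the
remarks in \S\ref{ss:Pt} apply and justify our change of coordinates.

Let $W\subseteq T$ be the non-planar locus.  At a point of $W\cap T_0$,
all maximal minors of $M'$ lie in $\mm^2$.  There are two ways in which
this can happen.  If $M'(0)$ has rank at most $r-2$, we are in a locus of
codimension six.  If it has rank $r-1$, then the six linear coefficients
of a $1\times2$ Schur complement must vanish, which gives codimension
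eight.  So $W\cap T_0$ has codimension at least six in $T_0$.

By Proposition~\ref{p:haiman}, $P(B)$ is a vector bundle on
$T\setminus W$ and commutes with base change.  By
Proposition~\ref{p:surface}, its restriction to $T_0$ agrees with a free
module outside codimension two.  So it is trivial on $T_0\setminus W$, and
by Lemma~\ref{l:lift} it is trivial on $T\setminus W$.  Its direct image
on $T$ is thus free.  This direct image is the pullback of $\Pt$, which is
therefore locally free at $Z$.

Finally, the isomorphism $\Pt\cong\Pt^*\otimes\det B$ holds on the planar
locus by Proposition~\ref{p:haiman}.  It extends across the complement,
which has codimension at least two. \qed

\subsection{Proof of Theorem~\ref{t:positivity}}

Let $A$ be an affine space with coordinates $a_{k,i}$, for $k=1,2,3$ and
$0\le i<n$.  Writing $x_1,x_2,x_3$ for $x,y,z$, give $a_{k,i}$ the same
degree as $x_k$.  The polynomials
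\[
\prod_{k=1}^3\ \prod_{i<\beta_k}(x_k-a_{k,i}),\qquad
\beta\text{ minimal in }\NN^3\setminus\pi,
\]
define the standard flat deformation of $Z_\pi$ to the points
$(a_{1,\alpha_1},a_{2,\alpha_2},a_{3,\alpha_3})$, $\alpha\in\pi$.  The
resulting map $A\to H_n$ is torus equivariant, and every orbit closure in
$A$ contains $0$.  By Theorem~\ref{t:duval}, the pullback $P_A$ of $\Pt$
is a free graded $\CC[A]$-module of rank $n!$.

The general fiber of $P_A$ is the algebra of functions on the $n!$
orderings of these points.  So every fiber affords the regular
representation.  Elements of $P_A$ are integral over $\CC[A]$, so their
values at the orderings are polynomials.  This gives a graded embedding
$P_A\subseteq\CC[A]^{n!}$, and proves (1).

For (2), restrict to the subspace where $a_{j,i}=0$ for $j\ne k$.  The two
factors of the torus other than the $k$-th act trivially on this subspace.
The doubly graded Frobenius series of the fibers is therefore constant
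along it.  At the origin this series is $\Ht_\pi|_{q_k=1}$.  Where the
$a_{k,i}$ are distinct, the subscheme is the disjoint union of the planar
monomial schemes of the slices, and we apply \eqref{e:product}.

For (3), use the perfect pairing on $R_{Z_\pi}$.  It takes values in the
fiber of $\det B$, which has degree $\delta$ and on which $S_n$ acts by
the sign character. \qed

\section{Complete intersections of order three}\label{s:cubic}

\subsection{Overview}

Let $H\subseteq H_n$ be the open set of local complete intersections.  It
is smooth of dimension $3n$.  Let
\[
G=\Hilb^4(\CC^3),
\]
let $B_4$ be the tautological bundle on $G$, and put $U=B_4^*$.  The
scheme $G$ is an irreducible normal Gorenstein variety of dimension $12$.
Its singular locus $\Sigma\cong\CC^3$ consists of the squares of maximal
ideals (\cite{Kat94}; see also \cite{Hu25}).

We also use the elementary description of subschemes of length $k\le4$
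supported at a given point.  The curvilinear ones form an irreducible
family of dimension $2k-2$, and the others have smaller dimension.  For
$k=4$, those which are not Gorenstein have ideal $\mm^2$, or
$(x^3,xy,y^2,z)$ in suitable formal coordinates.  They form a family of
dimension $4$.

Consider the incidence scheme
\[
N=\{(W,Z)\in G\times H:W\subseteq Z\},\qquad \tau\colon N\to H .
\]
The morphism $\tau$ is projective.  In \S\ref{ss:vanishing} we show that
$R^i\tau_*\Sym^2U=0$ for $i\ge3$ wherever the $n!$ property holds.  The
following two subsections concern $G$ alone.  They produce a class which
contradicts this vanishing when the equations of $Z$ have order three.

\subsection{A vanishing theorem}\label{ss:vanishing}

Given a flat family of subschemes $W$ of length $\ell$, the scheme of
pairs $(W,Z)$ with $W\subseteq Z\in H$ is smooth over the base of the
family, of relative dimension
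\begin{equation}\label{e:reldim}
3(n-\ell).
\end{equation}
Indeed, the three local generators of $I_Z$ lift to the ideal of any
deformation of $W$, and the relative tangent space is
$\Hom(I_Z,I_W/I_Z)$.

In particular, $N$ is Cohen-Macaulay of pure dimension $3n$.  Also, a
non-curvilinear $Z$ contains a non-curvilinear subscheme of length three,
and these form a family of dimension $5$.  So the non-curvilinear locus
has codimension at least four in $H$.

\begin{lem}\label{l:small}
For $d\ge1$, the locus in $H$ where the fiber of $\tau$ has dimension at
least $d$ has codimension greater than $2d$.
\end{lem}

\begin{proof}
Along a positive-dimensional irreducible component of a fiber, the cycle
of $W$ is constant and non-reduced.  It therefore suffices to show that
the triples $(W,W',Z)$, in which $W,W'\subseteq Z$ have the same
non-reduced cycle, form a family of dimension less than $3n$.  By
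\eqref{e:reldim}, we need the pairs $(W,W')$ whose union has length
$\ell$ to have dimension less than $3\ell$.

We count separately at each point of the support.  Let $k$ be its
multiplicity, and let $\ell$ now be the local length of the union.  For
$k=1$ the contribution is $3=3\ell$.  We claim it is less than $3\ell$ for
$k\ge2$.  If $\ell=k$, it is $3+(2k-2)<3k$.  If $\ell>k$, it is at most
$3+2(2k-2)$, which is less than $3\ell$ unless $k=4$ and $\ell=5$.  In
that case the bound is not attained, since two general curvilinear schemes
have a union of length $7$.
\end{proof}

\begin{lem}\label{l:acyclic}
Let $\Fcal$ be a vector bundle on $N$.  Then $\tau_*\Fcal$ is reflexive.
On any open set where it is locally free, $R^i\tau_*\Fcal=0$ for all
$i>0$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:small}, every component of $N$ dominates $H$, and the
preimage of a subset of codimension at least two has codimension at least
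two.  Since $N$ is Cohen-Macaulay, this gives reflexivity.

Suppose the second assertion fails, and let $\xi$ be a generic point of
the union of the supports of the higher direct images.  Let $c$ be the
codimension of $\xi$, and $d$ the dimension of the fiber over it.  Then
$d\ge1$ and $c>2d$.  Localize at $\xi$.  The dual of $R\tau_*\Fcal$ is
$R\tau_*(\Fcal^*\otimes\omega_N)$, which has cohomology only in degrees
$0,\dots,d$.  Local duality gives
\[
H^i_\xi(R\tau_*\Fcal)=0\qquad\text{for }i<c-d,
\]
and in particular for $i\le d$.

On the other hand, $H^i_\xi(\tau_*\Fcal)=0$ for $i<c$, and the higher
direct images have finite length.  As $d+1<c$, it follows that
$H^i_\xi(R\tau_*\Fcal)=(R^i\tau_*\Fcal)_\xi$ for $1\le i\le d$.  So all
higher direct images vanish at $\xi$, a contradiction.
\end{proof}

\begin{prop}\label{p:vanishing}
If $n\ge6$ and $Z\in H$ has the $n!$ property, then
$R^i\tau_*\Sym^2U=0$ near $Z$ for all $i\ge3$.
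\end{prop}

\begin{proof}
Shrink $H$ so that $\Pt$ is locally free and $B^*\cong B$ as
$B$-modules.  On $N$, dualizing $B\to B_4$ gives an exact sequence of
vector bundles
\[
0\to U\to B^*\to Q\to0 .
\]
We claim that for $j\le2$, the sheaf $\tau_*\ext^jQ$ is isomorphic to the
summand of $\Pt$ on which $S_4\times S_j\times S_{n-4-j}$ acts by the sign
character of $S_j$.

Both sheaves are reflexive, so we may work over the curvilinear locus.
The isomorphism $B^*\cong B$ identifies $Q$ with a quotient algebra of
$B$.  In a chart \eqref{e:chart}, $N$ is the scheme of monic
factorizations $p=p_1p_2$ with $\deg p_1=4$, and this quotient algebra is
$\Ocal_N[x]/(p_2)$.  The scheme $X_n$ is obtained from $N$ by ordering the
roots of $p_1$ and of $p_2$.  Evaluation at the first $j$ roots of $p_2$
maps $Q^{\otimes j}$ onto the $S_4\times S_{n-4-j}$ invariants of
$\Ocal_{X_n}$.  On the alternating parts it is a surjection of bundles of
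the same rank, hence an isomorphism.  The map does not depend on the
chart, so the claim follows.

By Lemma~\ref{l:acyclic}, the bundles $\Ocal_N$, $Q$ and $\ext^2Q$ have
no higher direct images.  Since $B$ is pulled back from $H$, the result
follows from the exact sequence
\[
0\to\Sym^2U\to\Sym^2B^*\to B^*\otimes Q\to\ext^2Q\to0 .\qedhere
\]
\end{proof}

\subsection{The dualizing sheaf of the punctual locus}

Let $V\subseteq G$ be the closure of the locus of curvilinear subschemes
supported at the origin.  It is a projective variety of dimension $6$.
Its open subset $V^\circ$ of Gorenstein subschemes has complement of
codimension at least two.  On $V^\circ$, the $B_4$-module $U$ is locally
free of rank one, so
\[
L=U/\mm U
\]
is a line bundle.

\begin{prop}\label{p:omega}
The dualizing sheaf of $V^\circ$ is $L^5$.
\end{prop}

\begin{proof}
Let $G^\circ\subseteq G$ be the locus of Gorenstein subschemes, which is
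smooth.  In the chart \eqref{e:chart}, the coordinate volume form is
$\pm\Delta^{-1}\prod_i dx_i\,dy_i\,dz_i$, where $\Delta$ is the
Vandermonde determinant of the roots of $p$.  The generator
$1\ext x\ext x^2\ext x^3$ of $\det B_4$ evaluates to $\Delta$.  So
$\omega_G\otimes\det B_4$ is trivial on the curvilinear locus.  The
complement has codimension at least two, and hence
$\omega_{G^\circ}\cong\det U$.

Let $F\to G^\circ$ be the universal family.  Its relative dualizing sheaf
is the line bundle given by the $B_4$-module $U$.  As in \cite{Hai98},
write $B_4=\Ocal\oplus B'$, where $B'$ is the kernel of the trace.  Let
$V'\subseteq F$ be the zero scheme of the evaluation map $B'\to\Ocal_F$
and the three functions $x,y,z$.  Its points are the Gorenstein subschemes
supported at the origin.  It embeds in $G^\circ$, since $B'$ maps to zero
in $\Ocal_{V'}$.

The scheme $V'$ has codimension six and is cut out by six equations in the
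Gorenstein scheme $F$.  The chart \eqref{e:chart} shows that it is
generically reduced.  So $V'=V^\circ$, and adjunction gives
\[
\omega_{V^\circ}\cong\det U\otimes L\otimes(\det B')^{-1}
\cong(\det U)^2\otimes L .
\]

For a local section $u$ of $U$ on $V^\circ$, let $h(u)\in(\det U)^2$ be
the determinant of the bilinear form $(b,b')\mapsto u(bb')$ on $B_4$.  It
is nowhere zero if $u$ generates $U$.  Multiplication by $b$ on $B_4$ has
determinant $b(0)^4$, so $h(bu)=b(0)^4h(u)$.  Thus $h$ gives an
isomorphism $L^4\cong(\det U)^2$.
\end{proof}

The sheaf $\omega_V$ is torsion-free and satisfies Serre's condition
$S_2$.  The surjection $U^{\otimes5}\to L^5$ therefore extends to a
non-zero symmetric map
\begin{equation}\label{e:sigma}
\sigma\colon U^{\otimes5}\to\omega_V .
\end{equation}

Let $\GL(3)$ act with standard representation $\langle x,y,z\rangle$.
Regular functions on $V^\circ$ are constant, so $\sigma$ is equivariant up
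to a power of the determinant.  To find the power, look at the point
$(x^4,y,z)$.  There $L^5$ has degree $-15$.  The cotangent space of $V$ has
characters $y/x^i$ and $z/x^i$ for $i=1,2,3$, so $\omega_V$ has degree
$-6$.  Thus $\sigma$ is an equivariant map to $\omega_V\otimes\det^{-3}$.

\begin{cor}\label{c:class}
There is a class $\theta\in H^6(G,\Sym^2U\otimes U^{\otimes3})$ which
transforms by $\det^{-3}$ and satisfies $\sigma(\theta)\ne0$ in
$H^6(V,\omega_V)$.
\end{cor}

\begin{proof}
By Serre duality, $\sigma$ is non-zero on
$H^6(V,\Sym^2U\otimes U^{\otimes3})$.  The variety $G$ is proper over the
affine variety $S^4\CC^3$, with fibers of dimension at most six.  So
restriction from $G$ to $V$ is surjective on $H^6$.  Complete reducibility
gives $\theta$.
\end{proof}

\subsection{Weights}

Consider the one-parameter subgroup of $\GL(3)$ under which $x,y,z$ have
weights $0,0,1$.  We call its weights {\it $z$-weights}.

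\begin{prop}\label{p:weights}
All $z$-weights of $H^4(G,U^{\otimes2})$ are positive.  All $z$-weights
of $H^5(G,U^{\otimes3})$ and of $H^6(G,U^{\otimes4})$ are at least $-2$.
\end{prop}

\begin{proof}
For $W\in G$, filter $\Ocal_W$ by degree in $z$.  The dimensions of the
graded pieces form a partition $\alpha$ of $4$.  This stratifies $G$ into
sets $G_\alpha$, whose partial unions in dominance order are open.  Taking
the associated graded is an affine morphism from $G_\alpha$ to its fixed
locus $F_\alpha$.  The variety $F_\alpha$ parametrizes nested subschemes
of the $(x,y)$-plane with lengths $\alpha$, and it is irreducible.

The singular locus $\Sigma$ lies in $G_{(3,1)}$.  Away from $\Sigma$ our
strata are the attracting sets of Bia{\l}ynicki-Birula \cite{Bia73}.  It
suffices to prove the stated bounds for the cohomology with supports in
each stratum.

Let $\Ncal$ be the normal bundle of the smooth part of $G_\alpha$.  The
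local cohomology sheaf of $\Ocal$ along it is concentrated in degree
$\operatorname{rk}\Ncal$, and has a filtration with quotients
$\Sym^k\Ncal\otimes\det\Ncal$ for $k\ge0$.  The $z$-weights of $\Ncal$
along $F_\alpha$ are positive, as are those of the fiber coordinates of
$G_\alpha\to F_\alpha$.  Let $\eta$ be the weight of $\det\Ncal$, and let
$-w$ be the least weight of $U$ along $F_\alpha$.  Then a smooth stratum
contributes only weights at least $\eta-lw$ to the cohomology of
$U^{\otimes l}$.

A general point of $F_\alpha$ is a disjoint union of schemes
$V(x-a,y-b,z^k)$, where $k$ runs through the parts of $\alpha'$.  By
\eqref{e:chart}, each of them contributes the weights $1,\dots,k-1$ twice
to $\Ncal$.  We get the following values.
\[
\begin{array}{c|cccc}
\alpha & (3,1) & (2,2) & (2,1,1) & (1,1,1,1)\\ \hline
\eta-lw & 2-l & 4-l & 6-2l & 12-3l
\end{array}
\]
The last three entries are positive for $l=2$, and at least $-2$ for
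$l=3,4$.  The open stratum $G_{(4)}$ is affine over $\Hilb^4(\CC^2)$,
whose Chow morphism has fibers of dimension at most three.  It contributes
nothing in degrees four and above.

It remains to treat $\alpha=(3,1)$, where $\Ncal$ has rank two.  Here
$F=F_\alpha$ is the universal family over $\Hilb^3(\CC^2)$.  It is proper
over $S^3\CC^2\times\CC^2$, with fibers of dimension at most two.  Let
$\Hcal^i$ be the local cohomology sheaves of $\Ocal_G$ along $G_\alpha$.
For $i\ne2$ they are supported on the affine variety $\Sigma$, so they have
no higher cohomology after tensoring with a vector bundle.  Near $\Sigma$,
the stratum is cut out by three equations, namely the coefficients of $z$
in $x^2$, $xy$, $y^2$ with respect to the basis $1,x,y,z$.  So
$\Hcal^i=0$ for $i>3$.  This stratum therefore contributes nothing in
degrees five and six.  In degree four it contributes a subquotient of
$H^2(\Hcal^2\otimes U^{\otimes2})$.

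Filter $\Hcal^2$ by the annihilators of the powers of the ideal of
$G_\alpha$.  Tensor the quotients with $U^{\otimes2}$ and push them down
to $F$.  Outside the affine closed set $F\cap\Sigma$, the only resulting
sheaf of non-positive weight is the line bundle
\[
\Lcal=\det\Ncal\otimes U_{-1}^{\otimes2},
\]
where $U_{-1}$ is the part of $U|_F$ of weight $-1$.  Sheaves supported on
$F\cap\Sigma$ do not affect $H^2$.  So we must show that a coherent
extension of $\Lcal$ to $F$ has no $H^2$.

This is top cohomology, so it can be checked on the two-dimensional fibers
of $F$.  These are translates of the punctual Hilbert scheme $Z_3$ of the
plane, and are reduced along the curvilinear locus $Z_3^\circ$.  By
duality it is enough to show that $\Hom(\Lcal,\omega)=0$ on $Z_3^\circ$.

The surface $Z_3^\circ$ is a line bundle over the $\PP^1$ of collinear
subschemes.  Near the point $(x,y^3)$ it has coordinates $c_1,c_2$ given
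by $x=c_1y+c_2y^2$.  A $\GL(2)$-equivariant line bundle on this $\PP^1$,
with character $x^ay^b$ at that point, has degree $b-a$.  Since $c_1$ and
$c_2$ have characters $x/y$ and $x/y^2$, the surface $Z_3^\circ$ is the
total space of $\Ocal(3)$, and $\omega$ has degree $-5$.

The corresponding point of $G$ is the ideal $(x,y^3,yz,z^2)$.  The
conormal space there is spanned by the coefficients of $z$ in $x$ and in
$y^3$.  The bundle $U_{-1}$ is trivial on $Z_3$.  So $\Lcal$ has character
$x^{-1}y^{-3}$, and degree $-2$.  We conclude that
\[
\Hom_{Z_3^\circ}(\Lcal,\omega)
=\bigoplus_{k\ge0}H^0\bigl(\PP^1,\Ocal(-3-3k)\bigr)=0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:cubic}}

Suppose that $Z$ has the $n!$ property.  Let $f_1,f_2,f_3\in\mm^3$ be
polynomials generating its ideal at the origin.  Note that $n\ge27$.

We first arrange that $f_1$ is a homogeneous cubic.  Since the $n!$
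property is open, we may perturb $f_1$ by a small cubic form so that its
initial form $g$ defines a smooth plane cubic.  The partial derivatives of
$g$ are then a regular sequence of quadrics, so the ideal they generate
contains every form of degree at least four.  Successive changes of
coordinates now remove all higher terms of $f_1$.  By \S\ref{ss:Pt}, this
formal change of coordinates preserves the $n!$ property.

Each $f_i$ is a section of $B_4$, that is, a map $U\to\Ocal_G$.  Let
\[
K=\ext^\bullet(U\oplus U\oplus U)
\]
be the Koszul complex of $f_1,f_2,f_3$, placed in degrees $-12,\dots,0$.
Its cohomology is supported on the subschemes of $V(f_1,f_2,f_3)$.  Those
supported at the origin form an open and closed part of this set.  Let
$\HH^i_0$ be the corresponding direct summand of the hypercohomology
$\HH^i(G,\Sym^2U\otimes K)$.

Along this part of the fiber of $\tau$, the scheme $N$ is cut out in
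$G\times H$ by lifts of the $f_i$ to the universal ideal.  These are
twelve equations, and $N$ has codimension twelve in a Cohen-Macaulay
scheme.  Their Koszul complex is thus a resolution of $\Ocal_N$ which is
flat over $H$.  Hence $\HH^i_0$ is a direct summand of the $i$-th
cohomology of the derived fiber of $R\tau_*\Sym^2U$ at $Z$.
Proposition~\ref{p:vanishing} gives
\begin{equation}\label{e:zero}
\HH^3_0=0 .
\end{equation}
We will contradict this by constructing a linear functional on $\HH^3_0$
and a class on which it is not zero.

\medskip\noindent{\it The functional.}
The term $K^{-3}$ has a summand $U\otimes U\otimes U$, with one factor
from each copy of $U$.  Project on it and apply $\sigma$.  We claim that
this defines a map of complexes
\begin{equation}\label{e:chain}
\Sym^2U\otimes K\to\omega_V[3].
\end{equation}
On $V$ we have $\mm^4B_4=0$, so $\mm f_i=0$ in $B_4$.  On $V^\circ$, the
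map $f_i\colon U\to\Ocal$ therefore factors through the line bundle $L$.
It follows that $f_i(u)u'-f_i(u')u$ maps to zero in $L$ for all $u,u'$.
So \eqref{e:chain} kills the image of $\Sym^2U\otimes K^{-4}$ on
$V^\circ$, and hence everywhere, since $\omega_V$ is torsion-free.

We obtain a map $\HH^3(G,\Sym^2U\otimes K)\to H^6(V,\omega_V)$.  It
factors through $\HH^3_0$, because $V$ consists of subschemes supported at
the origin.

\medskip\noindent{\it The class.}
Let $M_1$ be the space of cubic forms.  Let $M_2=M_3$ be the space of
polynomials of degree at most $e$, with $e$ large enough that
$f_i\in M_i$.  The natural maps $U\to M_i^*\otimes\Ocal_G$ give a
$\GL(3)$-equivariant complex
\[
\Kcal=\bigotimes_{i=1}^3\,\bigl[U\to M_i^*\otimes\Ocal_G\bigr]
\]
in degrees $-3,\dots,0$.  Evaluation at $f_1,f_2,f_3$ is a map of
complexes $\Kcal\to K$.  In degree $-3$ it is the inclusion of the summand
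$U^{\otimes3}$.  It is therefore enough to show that the class $\theta$ of
Corollary~\ref{c:class} lies in the image of
\[
\HH^3(G,\Sym^2U\otimes\Kcal)\to H^6(G,\Sym^2U\otimes U^{\otimes3}).
\]
Indeed, a preimage of $\theta$ would give a class on which our functional
takes the value $\sigma(\theta)\ne0$.

The obstruction lies in $\HH^4(G,\Sym^2U\otimes\Kcal^{\ge-2})$, and it
transforms by $\det^{-3}$.  This group is filtered by subquotients of
\[
H^{l+2}\bigl(G,\Sym^2U\otimes U^{\otimes(l-2)}\bigr)\otimes M_I^*,
\qquad l=5-|I|,
\]
where $I$ is a non-empty subset of $\{1,2,3\}$ and
$M_I=\bigotimes_{i\in I}M_i$.  So the obstruction vanishes unless, for some
$I$, an irreducible constituent of $M_I\otimes\det^{-3}$ occurs in
$H^{l+2}(G,U^{\otimes l})$.

Suppose $|I|\le2$, so that $l=3$ or $4$.  By the Pieri rule, the highest
weight $\lambda$ of any constituent of $M_I$ has $\lambda_3=0$.  Each
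constituent of $M_I\otimes\det^{-3}$ then contains the $z$-weight $-3$.
Suppose instead $|I|=3$, so that $l=2$.  Since $M_1$ consists of cubics,
the Pieri rule gives $\lambda_3\le3$.  Each constituent of
$M_I\otimes\det^{-3}$ then contains the $z$-weight $\lambda_3-3\le0$.
Proposition~\ref{p:weights} excludes both cases.

So $\theta$ lifts, and $\HH^3_0\ne0$, contrary to \eqref{e:zero}. \qed

\section{Applications and problems}\label{s:other}

\subsection{Galois closures of projections}

Theorem~\ref{t:duval} has a global consequence whose statement does not
involve Hilbert schemes.

\begin{cor}
Let $Y\subseteq\PP^{r+3}$ be a smooth complete intersection of a quadric
and two other hypersurfaces, of degree $n$.  Project $Y$ onto $\PP^r$ from
a plane which is disjoint from $Y$ and meets the quadric in a smooth
conic.  Assume that the discriminant of the projection is reduced.  Let
$\gamma\colon\widetilde Y\to\PP^r$ be the Galois closure, that is, the
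normalization of $\PP^r$ in the cover of orderings of the unramified
fibers.  Then $\gamma_*\Ocal_{\widetilde Y}$ is a direct sum of $n!$ line
bundles.  In particular, $\widetilde Y$ is Cohen-Macaulay and
\[
H^i\bigl(\widetilde Y,\gamma^*\Ocal(k)\bigr)=0
\qquad\text{for $0<i<r$ and all $k$}.
\]
\end{cor}

\begin{proof}
The affine cone over $Y$ is a $\CC^*$-equivariant flat family of
subschemes of $\CC^3$ over $\CC^{r+1}$.  Its central fiber is a complete
intersection on a quadric cone of rank three.  By Theorem~\ref{t:duval},
the pullback of $\Pt$ is a free graded module.  The spectrum of this
algebra is thus Cohen-Macaulay.  At a general point of the discriminant
the fiber has just one double point, and the cover is \'etale locally
obtained by extracting a square root of the discriminant.  So the spectrum
is regular in codimension one, hence normal, and it is the cone over
$\widetilde Y$.
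\end{proof}

\subsection{Double points}

A complete intersection at the origin which is covered by neither
Theorem~\ref{t:duval} nor Theorem~\ref{t:cubic} has a general surface with
a double point that is not du Val.  Among boxes, the remaining cases are
$2\times b\times c$ with $1/b+1/c\le1/2$.  Each of these deforms to a
scheme having a $2\times4\times4$ or a $2\times3\times6$ box as a local
component.  These two boxes and the cube $3\times3\times3$ correspond to
the three simple elliptic hypersurface singularities, and
Theorem~\ref{t:cubic} settles only the cube.

\begin{prob}
Is every complete intersection at the origin which has the $n!$ property
du Val?  In particular, does the box $a\times b\times c$ have the $n!$
property only when $1/a+1/b+1/c>1$?
\end{prob}

\subsection{Combinatorial formulas}

Our construction of $\Ht_\pi$ is indirect.  We do not assert that
$R_{Z_\pi}$ is generated by the coordinate functions, as it is in the
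plane, so we have no description of it by derivatives of a determinant.

\begin{prob}
For a du Val plane partition $\pi$, find three statistics on the fillings
of $\pi$ whose generating function is $\Ht_\pi$.
\end{prob}

\end{document}
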